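\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\frakl}{\mathfrak{l}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Dil}{Dil}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}

\title[Degrees of Lipschitz maps from balls]{The degree growth of Lipschitz maps from balls depends only on the cohomology ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D_M(R)$ be the largest degree of a $1$-Lipschitz map from the Euclidean $n$-ball of radius $R$ to a closed $n$-manifold $M$. For simply connected $M$, we show that $D_M$ is determined up to a constant factor by the real cohomology ring, and that it is monotone under embeddings of rings. It is never smaller than $R^n$ divided by a power of $\log R$, even though self-maps of non-formal manifolds lose a power of the Lipschitz constant. The main step is an existence theorem. Bounded closed forms on $\R^n$ that satisfy the cup product relations of a simply connected target, with bounded primitives, are pullbacks under a Lipschitz map, up to differentials of forms of sublinear growth. We illustrate the result in dimension seven.
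\end{abstract}

\maketitle

\section{Introduction}
We want to know how many times a large Euclidean ball can be wrapped around a closed manifold without being stretched. For a closed, connected, oriented Riemannian manifold $M$ of dimension $n$, write
$$D_M(R)=\sup\Big\{\Big|\int_{B_R}f^*\vol_M\Big| \,:\, f:B_R\to M \text{ is $1$-Lipschitz}\Big\},$$
where $B_R\subset\R^n$ is the ball of radius $R$. This is at most a multiple of $R^n$. Gromov \cite[2.41]{Gro99} calls $M$ \emph{elliptic} if one Lipschitz map defined on all of $\R^n$ attains this rate along a sequence of radii.

The corresponding question for self-maps was studied by Berdnikov, Guth and Manin \cite{BGM24}, who divided simply connected manifolds into three classes. The maximal degree of an $L$-Lipschitz self-map is comparable to $L^n$ if $M$ is scalable in the sense of \cite{BM22}. It is smaller by a logarithmic factor if $M$ is formal but not scalable, and it is at most $L^s$ for some $s<n$ if $M$ is not formal. For balls, they proved that
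\begin{equation}\label{Upper}
D_M(R)\leq CR^n(\log R)^{-c}\quad\text{for some $c>0$, unless $H^*(M;\R)$ embeds in $\wedge^*\R^n$,}
\end{equation}
and their self-maps give lower bounds when $M$ is formal. This leaves open how much is lost on a ball when $M$ is not formal. Recently, Manin and Young \cite{MY26} found a non-formal $7$-manifold for which nothing is lost, and asked how general this phenomenon is.

We show that the failure of formality never costs more than a constant factor, whatever the growth of $D_M$ may be.

\begin{theorem}\label{th:degree}
Let $M$ be a closed simply connected Riemannian $n$-manifold.
\begin{enumerate}[\rm (a)]
\item Let $M'$ be a closed, connected, oriented Riemannian $n$-manifold. If there is an injective homomorphism of graded algebras $H^*(M;\R)\to H^*(M';\R)$, then there is $c>0$ such that
$$D_M(R)\geq c\,D_{M'}(R)\qquad\text{for all $R\geq 2$.}$$
\item There are $c,e>0$ such that $D_M(R)\geq cR^n(\log R)^{-e}$ for all $R\geq2$.
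\end{enumerate}
\end{theorem}

The theorem has the following consequences for simply connected manifolds.
\begin{enumerate}[$\bullet$]
\item Manifolds with isomorphic real cohomology rings have the same function $D_M$ up to a constant factor.
\item The three classes of \cite{BGM24} become two. If $H^*(M;\R)$ embeds in $\wedge^*\R^n$, we can take $M'$ to be a torus, and $D_M(R)$ is comparable to $R^n$. Otherwise, $R^n/D_M(R)$ lies between two positive powers of $\log R$, up to constants. We do not determine these powers.
\item The polynomial loss for self-maps of a non-formal manifold is a global effect, which disappears when the domain is a ball.
\end{enumerate}

Theorem~\ref{th:degree} follows from a description of the forms that can be pulled back by Lipschitz maps. Let $Y$ be a compact simply connected Riemannian manifold of any dimension, possibly with boundary. Choose smooth closed forms $\alpha_i$ whose classes are a basis of $H^{>0}(Y;\R)$, and write $[\alpha_i][\alpha_j]=\sum_k c_{ij}^k[\alpha_k]$.

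\begin{theorem}\label{th:main}
Let $n\geq2$, $b>0$ and $\kappa=1/(2n^2)$. There is a constant $C$ with the following property. Let $a_i$ and $\xi_{ij}$ be forms on $\R^n$, bounded by $b$, with $\deg a_i=\deg\alpha_i$ and
\begin{equation}\label{Relations}
da_i=0,\qquad a_i\wedge a_j-\sum_k c_{ij}^k a_k=d\xi_{ij}.
\end{equation}
Then there are a $C$-Lipschitz map $f:\R^n\to Y$ and forms $\beta_i$ such that
$$f^*\alpha_i=a_i+d\beta_i,\qquad |\beta_i(x)|\leq C(1+|x|)^{1-\kappa}.$$
\end{theorem}

The forms $f^*\alpha_i$ of any Lipschitz map satisfy \eqref{Relations} with bounded $\xi_{ij}$. Hence, up to the stated error, the cup products are the only obstruction. The forms $a_i$ may oscillate at every scale, and this is needed for Theorem~\ref{th:degree}, where we have no information about the maps that realize $D_{M'}$. The special case of constant forms gives a criterion for ellipticity, see Corollary~\ref{cor:elliptic}.

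The idea of confining an error to thin sets and passing it on to larger and larger scales is due to Manin and Young \cite{MY26}, who construct such sets explicitly in their examples. We replace their construction with a statement valid for every target, Proposition~\ref{prop:lower}. It rests on the shadowing principle of Manin \cite{Man19} and the efficient self-maps of formal spaces from \cite{BGM24}, and it treats $Y$ as a perturbation of a formal space in the manner of \cite{HS79}. This proposition loses a small power of the scale on a family of thin walls. We remove the loss by composing with a map of $\R^n$ that contracts the walls. The latter map is built from corrugations of Nash--Kuiper type, and is related to the snowflaked hyperplanes of \cite{DT99}.

The paper is organized as follows. Section~\ref{sec:Conn} describes maps to $Y$ by flat connections with values in a Quillen model. In Section~\ref{sec:Lower} we show how to lower the scale at which a connection is bounded. Section~\ref{sec:Walls} produces a connection that is bounded away from thin walls, and Section~\ref{sec:Contract} constructs the maps that contract them. The two theorems are proved in Section~\ref{sec:Proofs}, and Section~\ref{sec:Seven} treats examples in dimension seven.

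\subsection{Notation and conventions}
By a form we mean a locally flat form in the sense of Whitney \cite{Whi57}, so that the form and its differential have locally bounded measurable coefficients. Such forms can be multiplied and pulled back by Lipschitz maps, and the usual rules for $d$ hold. Inequalities between norms of forms hold almost everywhere. A form on a cube or a ball is extended to $\R^n$ by pulling it back with the nearest point retraction.

The letters $C$ and $c$ denote positive constants that may change from line to line. Unless we say otherwise, they depend only on $n$, $Y$, the forms $\alpha_i$, the bound $b$, and a parameter $\ve$ when there is one.

\section{Connections with values in a Quillen model}\label{sec:Conn}

\subsection{The Quillen model and its dilations}
We refer to \cite{FHT01,Tan83} for rational homotopy theory. Let $(\frakl,\partial)$ be the minimal Quillen model of $Y$ over $\R$. Thus $\frakl$ is the free graded Lie algebra on $V=\bigoplus_{k\geq1}V_k$, where $V_k=H_{k+1}(Y;\R)$. Write $\frakl_{k,\ell}$ for the elements of degree $k$ and bracket length $\ell$. This space is finite dimensional, and it vanishes for $\ell>k$. The differential has degree $-1$ and decomposes as $\partial=\partial_2+\partial_3+\cdots$, where the derivation $\partial_j$ raises the length by $j-1$. The term $\partial_2$ is dual to the cup product, and $(\frakl,\partial_2)$ is the Quillen model of the formal space with the cohomology ring of $Y$.

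Let $\delta_\nu$ be the automorphism that multiplies $\frakl_{k,\ell}$ by $\nu^{k+\ell}$, and put $\partial^t=\sum_{j\geq2}t^{j-2}\partial_j$. Then
$$\delta_\nu\,\partial^t=\partial^{\nu t}\,\delta_\nu .$$
The differentials $\partial^t$ therefore connect $\partial^1=\partial$ with $\partial^0=\partial_2$.

\subsection{Connections and gauge transformations}
For $\omega=\sum_k\omega^k$ with $\omega^k\in\Omega^k(X)\otimes\frakl_{k-1}$, define the curvature
$$F_t(\omega)=d\omega+\partial^t\omega+\tfrac12[\omega,\omega].$$
We call $\omega$ a \emph{$t$-connection} if $F_t(\omega)=0$. These are the flat formal connections of Chen \cite{Che77}. We write $\omega_\ell$ for the part of length $\ell$. The map $\delta_\nu$ takes $t$-connections to $\nu t$-connections.

A \emph{gauge} is an element $u=\sum_ku^k$ with $u^k\in\Omega^k(X)\otimes\frakl_k$. Gauges form a group under the Baker--Campbell--Hausdorff product, and they act on $t$-connections by the finite sum
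\begin{equation}\label{Gauge}
u\cdot\omega=\omega-\sum_{j\geq0}\frac{\ad_u^j}{(j+1)!}\big(du+\partial^tu+[\omega,u]\big).
\end{equation}
Both $\partial^t$ and the bracket raise the length. Hence, adding an element $v$ of length $\ell$ to $u$ changes $u\cdot\omega$ by $-dv$ and by terms of greater length. In particular, $(u\cdot\omega)_1=\omega_1-du_1$.

Fix a norm on each $\frakl_{k,\ell}$, and use the maximum norm on direct sums. The \emph{dilatations} of a connection and of a gauge are the functions
$$\Dil\omega=\max_k|\omega^k|^{1/k},\qquad \Dil u=\max_k\max\big\{|u^k|^{1/k},|du^k|^{1/(k+1)}\big\}.$$
For $t\in[0,1]$ and $\nu\geq1$, counting form degrees gives
\begin{equation}\label{DilEst}
\Dil(u\cdot\omega)\leq C\max\{\Dil u,\Dil\omega\},\qquad \Dil(\delta_\nu\omega)\leq\nu^2\Dil\omega .
\end{equation}
An estimate like the first one holds for the product of two gauges.

For $\Lambda,S\geq1$, we say that a $1$-connection or a gauge is \emph{$(\Lambda,S)$-bounded} if its image under $\delta_{1/S}$ has dilatation at most $\Lambda/S$. Explicitly, this means
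$$|\omega^k_\ell|\leq\Lambda^kS^{\ell-1},\qquad\text{or}\qquad |u^k_\ell|\leq\Lambda^kS^{\ell},\quad|du^k_\ell|\leq\Lambda^{k+1}S^{\ell-1}.$$
We call $S$ the \emph{scale}. The condition becomes weaker as $\Lambda$ or $S$ increases. A $(\Lambda,S)$-bounded connection is $(\Lambda S,1)$-bounded. By \eqref{DilEst}, a $(\Lambda,S)$-bounded gauge takes it to a $(C\Lambda,S)$-bounded connection.

\begin{lemma}\label{lemma:Poincare}
Let $t\in[0,1]$ and $\tau,b'>0$. In {\rm (a)} and {\rm (b)}, the domain is a cube, and $C$ depends on $b'$ and on an upper bound for its side.
\begin{enumerate}[\rm (a)]
\item If $|\theta|,|d\theta|\leq b'$ and $|F_t(\theta)|\leq\tau$, there is a $t$-connection $\omega$ with $|\omega-\theta|\leq C\tau$. If $F_t(\theta)$ only has terms of length at least $\ell$, then so does $\omega-\theta$.
\item If $\omega,\omega'$ are $t$-connections bounded by $b'$ and $|\omega-\omega'|\leq\tau$, then $\omega'=u\cdot\omega$ with $|u|,|du|\leq C\tau$. If $\omega_1=\omega_1'$, then $u_1=0$.
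\item Let $X$ be a compact Riemannian manifold or a finite simplicial complex. The two ends of a $t$-connection on $X\times[0,1]$ that is bounded by $b'$ differ by a gauge $u$ with $|u|,|du|\leq C$. Here $C$ depends on $b'$ and $\dim X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be the radial homotopy operator of the cube. It is bounded in the supremum norm, and $dP\gamma=\gamma$ for closed forms $\gamma$ of positive degree. We use induction on the length, which ends after finitely many steps.

For (a), let $F_\ell$ be the shortest nonzero part of $F=F_t(\theta)$. It is closed by the Bianchi identity $dF+\partial^tF+[\theta,F]=0$. Replacing $\theta$ with $\theta-PF_\ell$ removes $F_\ell$ and changes the longer parts of the curvature by at most $C\tau$.

For (b), start with $u=0$. The shortest nonzero part $\gamma$ of $u\cdot\omega-\omega'$ is closed, since both terms have zero curvature. Replacing $u$ with $u+P\gamma$ removes $\gamma$ and changes the longer parts by at most $C\tau$.

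For (c), apply the proof of (b) to the given connection and the pullback of its restriction to $X\times\{0\}$. Use integration along the interval, starting from $0$, in place of $P$. All the gauges obtained vanish on $X\times\{0\}$, and so every $\gamma$ restricts to zero there and equals $dP\gamma$. Finally, restrict to $X\times\{1\}$.
\end{proof}

\subsection{Connections induced by maps}\label{sec:Maps}
A $t$-connection on $X$ is the same as a homomorphism from the Chevalley--Eilenberg algebra $C^*(\frakl,\partial^t)$ to $\Omega^*(X)$. We call a smooth $t$-connection $\omega_Z$ on a compact simply connected Riemannian manifold $Z$, possibly with boundary, a \emph{model} if this homomorphism is a quasi-isomorphism. The manifold $Y$ has a model $\omega_Y$ with $t=1$. After a gauge transformation, we may assume that
$$(\omega_Y)_1=\sum_i\alpha_i\otimes X_i$$
for a basis $X_i$ of $V$.

We use the shadowing principle \cite[Theorem 4-1]{Man19} in the following form. Let $m:\calM\to\Omega^*(Z)$ be a minimal Sullivan model, and let $X$ be a finite $n$-dimensional simplicial complex with the standard metric. Let $\varphi:\calM\to\Omega^*(X)$ be homotopic to the pullback of $m$ by some map, and suppose that it is bounded by $b'$ on generators. Then there is a $C$-Lipschitz map $g:X\to Z$ such that $\varphi$ and $g^*m$ are joined by a homotopy $\calM\to\Omega^*(X\times[0,1])$ that is bounded by $C$ on generators. The constant depends on $Z$, $m$, $n$ and $b'$, but not on $X$. Generators of degree greater than $n$ may be sent to zero, by minimality.

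\begin{lemma}\label{lemma:Shadow}
Let $\omega_Z$ be a model with $t\in\{0,1\}$. There is a constant $C$, depending on $n$ and $(Z,\omega_Z)$, with the following property. Let $Q\subset\R^n$ be a cube that is a union of unit cubes, and let $\lambda:Q\to[1,\infty)$ be such that $\log\lambda$ is $1$-Lipschitz. If $\omega$ is a $t$-connection on $Q$ with $\Dil\omega\leq\lambda$, then there are a Lipschitz map $g:Q\to Z$ and a gauge $u$ with
$$u\cdot\omega=g^*\omega_Z,\qquad|dg|\leq C\lambda,\qquad\Dil u\leq C\lambda.$$
\end{lemma}

\begin{proof}
We first make $\omega$ smooth. For a mollifier $\rho$ of radius $s$, we have $\gamma-\gamma*\rho=dP_s\gamma+P_sd\gamma$, where $P_s$ preserves smooth forms and has norm $O(s)$. If the parts of $\omega$ of length less than $\ell$ are smooth, then so is $d\omega_\ell$. The gauge $P_s\omega_\ell$ then replaces $\omega_\ell$ with the smooth form $\omega_\ell*\rho+P_sd\omega_\ell$, and changes the longer parts by $O(s)$. For small $s$, doing this for each $\ell$ changes the bounds only by a constant factor.

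Divide each unit cube of $Q$ dyadically into cubes with side comparable to the value of $1/\lambda$ at its center. In adjacent unit cubes, these sides have bounded ratio. Coning from the centers of faces, in order of increasing dimension, gives a triangulation $X$ with boundedly many shapes of simplices. Its standard metric is comparable to $\lambda|dx|$, and $\omega$ is bounded by $C$ in this metric.

Choose inverse homotopy equivalences $i:\calM\to C^*(\frakl,\partial^t)$ and $p:C^*(\frakl,\partial^t)\to\calM$, with $\calM$ minimal, and a homotopy from $\id$ to $ip$. Since $X$ is contractible, the shadowing principle applies to $\varphi=\omega\circ i$ and $m=\omega_Z\circ i$. We obtain a $C$-Lipschitz map $g$ and bounded homotopies
$$\omega\simeq\omega\circ ip\simeq g^*\omega_Z\circ ip\simeq g^*\omega_Z.$$
The result follows from Lemma~\ref{lemma:Poincare}(c).
\end{proof}

\section{Lowering the scale of a connection}\label{sec:Lower}

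\subsection{The formal case}
Let $K$ be a formal, simply connected, finite complex with the rational cohomology ring of $Y$. We replace it with a homotopy equivalent compact Riemannian manifold with boundary. It has a model $\omega_K$ with $t=0$.

By \cite[Section 3]{BGM24}, there are $d\geq0$ and an increasing geometric sequence of integers $q$ such that $K$ has self-maps $r_q$ with
\begin{equation}\label{SelfMaps}
|dr_q|\leq Cq(\log q)^d,\qquad (r_q)_*=q^k\id\ \text{ on }H_k(K;\R)\text{ for all $k$.}
\end{equation}
Passing from the complex to the manifold only changes $C$, and we may take $r_q$ to be smooth.

\begin{lemma}\label{lemma:Formal}
For every $\ve>0$ there are $q\geq2$ and $\Gamma\geq1$ with the following property. If $Q$ and $\lambda$ are as in Lemma~\ref{lemma:Shadow} and $\omega$ is a $0$-connection on $Q$ with $\Dil\omega\leq\lambda$, then there is a gauge $u$ with
$$\Dil u\leq\Gamma\lambda,\qquad\Dil\big(\delta_q(u\cdot\omega)\big)\leq\tfrac14q^{1+\ve}\lambda.$$
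\end{lemma}

\begin{proof}
Choose $r=r_{q_0}$ with $|dr|\leq q_0^{1+\ve/2}$. The connection $r^*\omega_K$ is homotopic to $\sigma(\omega_K)$, where the endomorphism $\sigma$ of $(\frakl,\partial_2)$ is a Quillen model of $r$. Its linear part is $r_*$, so $\sigma-\delta_{q_0}$ raises the length.

On $\frakl_k$, the map $\sigma$ is therefore block triangular, with the distinct scalars $q_0^{k+\ell}$ on the diagonal. For $x\in\frakl_{k,\ell}$, let $\pi(x)\in\frakl_k$ be the unique solution of $\sigma\pi(x)=q_0^{k+\ell}\pi(x)$ that equals $x$ modulo longer terms. Uniqueness shows that $\pi$ preserves brackets. It also shows that $\pi$ commutes with $\partial_2$, because $\partial_2$ preserves $k+\ell$. Thus $\pi$ is an automorphism with $\sigma\pi=\pi\delta_{q_0}$. After replacing $\omega_K$ with the model $\pi^{-1}\omega_K$, we may assume that $r^*\omega_K\simeq\delta_{q_0}\omega_K$.

Let $q=q_0^j$. Then $(r^j)^*\omega_K\simeq\delta_q\omega_K$, so Lemma~\ref{lemma:Poincare}(c) gives a gauge $v$ on $K$ with $\delta_q(v\cdot\omega_K)=(r^j)^*\omega_K$. Apply Lemma~\ref{lemma:Shadow} to get $u'\cdot\omega=g^*\omega_K$, and let $u$ be the product of $g^*v$ and $u'$. Then $\Dil u\leq\Gamma\lambda$, where $\Gamma$ depends on $j$. Furthermore,
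$$\Dil\big(\delta_q(u\cdot\omega)\big)=\Dil\big((r^j\circ g)^*\omega_K\big)\leq Cq^{1+\ve/2}\lambda,$$
where $C$ does not depend on $j$. It remains to take $j$ large.
\end{proof}

\subsection{Passing to the full differential}
For small $t$, a $t$-connection is close to a $0$-connection on every cube of a fixed size. We can then use Lemma~\ref{lemma:Formal} in the cubes of a grid, at the cost of a large constant near their boundaries. Shifting the grid at each step ensures that every point pays this cost only a bounded number of times.

\begin{lemma}\label{lemma:Block}
For every $\ve>0$ there are $N\geq2$, $E>0$ and $t_0\in(0,1/N]$ with the following property. Let $A\subset\R^n$ be open, let $B\subset\R^n$ be closed, and let $t\leq t_0$. Let $\omega$ be a $t$-connection on $\R^n$ with $\Dil\omega\leq1$ outside $B$ and $\Dil(\delta_N\omega)\leq N$ on $A$. Then there are a $t$-connection $\omega'$ and a $V$-valued form $\beta$ with $\omega'_1=\omega_1+d\beta$ such that
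\begin{enumerate}[\rm (a)]
\item $\omega'=\omega$ and $\beta=0$ on $B$, and also where $\dist(x,\R^n\setminus A)>E$;
\item $\omega'$ and $\beta$ are bounded by $C$ outside $B$;
\item $\Dil(\delta_N\omega')\leq N^{1+\ve}$ where $\dist(x,B)>E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $q$ and $\Gamma$ from Lemma~\ref{lemma:Formal} for $\ve/2$. By \eqref{DilEst}, there is $\Gamma_1\geq1$ such that
\begin{equation}\label{Cutoff}
\Dil\big(\delta_q((\chi u)\cdot\theta)\big)\leq\Gamma_1\lambda
\end{equation}
whenever $\lambda\geq1$, $\Dil\theta\leq\lambda$, $\Dil u\leq2\Gamma\lambda$, and $\chi$ is a $1$-Lipschitz function with values in $[0,1]$. Choose positive integers $J$ and $w$ with
$$\Gamma_1^{n+1}\leq q^{\ve J/2},\qquad w\geq J\log\Gamma_1,$$
and put $N=q^J$.

For $0\leq i<J$, the $i$-th grid consists of the hyperplanes $x_j\in10w(i+J\Z)$, $1\leq j\leq n$. Let $e_i(x)$ be the distance to this grid, and write
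$$h_i(x)=\dist(x,\R^n\setminus A)-10wi.$$
Choose $(1/w)$-Lipschitz functions $\chi_i,\eta_i:\R^n\to[0,1]$ such that
\begin{align*}
\chi_i&=0\ \text{ if } e_i\leq w\text{ or }h_i\geq4w, & \chi_i&=1\ \text{ if } e_i\geq2w\text{ and }h_i\leq3w,\\
\eta_i&=1\ \text{ if } e_i\leq3w\text{ or }h_i\in[2w,5w], & \eta_i&=0\ \text{ if } e_i\geq4w\text{ and }h_i\notin(w,6w).
\end{align*}
At any point, $e_i<4w$ for at most $n$ indices, and $h_i\in(w,6w)$ for at most one. Hence $\sum_i\eta_i\leq n+1$. The functions
$$\lambda_i=q^{(1+\ve/2)i}\,\Gamma_1^{\eta_0+\dots+\eta_{i-1}},\qquad0\leq i\leq J,$$
therefore satisfy $1\leq\lambda_i\leq N^{1+\ve}$, and each $\log\lambda_i$ is $1$-Lipschitz. Let $E_0=10wJ\sqrt n+1$, which exceeds the diameter of the cubes of the grids. Put $B_i=\{\dist(\cdot,B)\leq iE_0\}$ and $E=JE_0$.

Starting with $\omega^{(0)}=\omega$, we construct $q^it$-connections $\omega^{(i)}$ with $\Dil\omega^{(i)}\leq\lambda_i$ outside $B_i$. Let $Q$ be a cube of the $i$-th grid that is disjoint from $B_i$. On $Q$ we have $F_0(\omega^{(i)})=(\partial^0-\partial^{q^it})\omega^{(i)}=O(t)$. By Lemma~\ref{lemma:Poincare}(a), there is a $0$-connection $\theta_Q$ with $|\theta_Q-\omega^{(i)}|\leq Ct$. If $t_0$ is small, then $\Dil\theta_Q\leq2\lambda_i$. Lemma~\ref{lemma:Formal} gives a gauge $u_Q$ with
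$$\Dil u_Q\leq2\Gamma\lambda_i,\qquad\Dil\big(\delta_q(u_Q\cdot\theta_Q)\big)\leq\tfrac12q^{1+\ve/2}\lambda_i.$$
Let $u^{(i)}$ equal $\chi_iu_Q$ on each such cube and zero elsewhere, and put
$$\omega^{(i+1)}=\delta_q\big(u^{(i)}\cdot\omega^{(i)}\big).$$

Consider a point $x\notin B_{i+1}$. Every cube of the $i$-th grid that contains $x$ is disjoint from $B_i$. There are three cases.
\begin{enumerate}[$\bullet$]
\item If $\eta_i(x)=1$, then $\Dil\omega^{(i+1)}\leq\Gamma_1\lambda_i\leq\lambda_{i+1}$ by \eqref{Cutoff}.
\item If $\eta_i(x)<1$ and $h_i(x)<2w$, then $\chi_i=1$ near $x$. The action \eqref{Gauge} is polynomial in $t$, $u$, $du$ and $\omega$, so $\omega^{(i+1)}$ differs from $\delta_q(u_Q\cdot\theta_Q)$ by at most $Ct$. For small $t_0$, its dilatation is at most $q^{1+\ve/2}\lambda_i\leq\lambda_{i+1}$.
\item If $\eta_i(x)<1$ and $h_i(x)>5w$, then $\chi_0,\dots,\chi_i$ all vanish near $x$, and $\omega^{(i+1)}=\delta_{q^{i+1}}\omega$. On $A$ we have $|\omega^k_\ell|\leq N^{1-\ell}$, so the dilatation is at most $q^{i+1}\leq\lambda_{i+1}$.
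\end{enumerate}
This completes the induction. Put $\omega'=\delta_{1/N}\omega^{(J)}$ and $\beta=-\sum_i\delta_{q^{-i}}u^{(i)}_1$. We have proved (c). The gauges $u^{(i)}$ and their differentials are bounded by $C$, and they vanish on the two sets in (a). This gives (a) and (b).
\end{proof}

\begin{proposition}\label{prop:lower}
For every $\ve>0$ there is $C_0\geq1$ with the following property. Let $A\subset\R^n$ be open, let $B\subset\R^n$ be closed, and let $\Lambda,S\geq1$. Put $\Lambda'=C_0\Lambda S^\ve$. Let $\omega$ be a $1$-connection on $\R^n$ that is $(\Lambda,S)$-bounded outside $B$ and $(\Lambda,1)$-bounded on $A$. Then there are a $1$-connection $\omega'$ and a $V$-valued form $\beta$ with $\omega'_1=\omega_1+d\beta$ such that
\begin{enumerate}[\rm (a)]
\item $\omega'=\omega$ and $\beta=0$ on $B$, and also where $\dist(x,\R^n\setminus A)>C_0S$;
\item $\omega'$ is $(\Lambda',S)$-bounded outside $B$, and $|\beta|\leq(\Lambda')^nS$;
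\item $\omega'$ is $(\Lambda',1)$-bounded where $\dist(x,B)>C_0S$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $N$, $E$ and $t_0$ from Lemma~\ref{lemma:Block}. Put $s_j=SN^{-j}$, $\Lambda_j=\Lambda N^{\ve j}$ and $d_j=E(s_0+\dots+s_{j-1})\leq2ES$. Define
$$A_j=\{\dist(\cdot,\R^n\setminus A)>d_j\},\qquad B_j=\{\dist(\cdot,B)\leq d_j\}.$$
Suppose that $\omega^{(j)}$ is $(\Lambda_j,s_j)$-bounded outside $B_j$ and equals $\omega$ on $A_j$. This holds for $\omega^{(0)}=\omega$.

As long as $s_j\geq1/t_0$, we apply Lemma~\ref{lemma:Block} to $\delta_{1/s_j}\omega^{(j)}$, $A_j$ and $B_j$, after multiplying all distances by $\Lambda_j/s_j$. The hypothesis on $A_j$ holds because $s_{j+1}\geq1$, so that $\omega$ is $(\Lambda,s_{j+1})$-bounded there. Undoing the two rescalings, we get a connection $\omega^{(j+1)}$ that is $(\Lambda_{j+1},s_{j+1})$-bounded outside $B_{j+1}$ and equals $\omega$ on $A_{j+1}$. It is unchanged on $B_j$ and $(C\Lambda_j,s_j)$-bounded outside $B_j$. Its part of length one has changed by the differential of a form of size at most $C\Lambda_j^ns_j$, which vanishes on $B_j$ and on $A_{j+1}$.

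We stop at the first $j$ with $s_j<1/t_0$, and let $\omega'=\omega^{(j)}$. Then $\Lambda_j\leq\Lambda S^\ve$, and $\omega'$ is $(\Lambda_j/t_0,1)$-bounded outside $B_j$. The three statements follow, since the numbers $s_j$ have sum at most $2S$.
\end{proof}

\section{Connections that are bounded away from thin walls}\label{sec:Walls}
Let $a_i$ and $\xi_{ij}$ be as in Theorem~\ref{th:main}, and put $a=\sum_ia_i\otimes X_i$. Fix $\ve>0$, take $C_0$ from Proposition~\ref{prop:lower}, and let $C_1=2C_0+4$.

\subsection{Tiles and local solutions}
Starting from a large number $R_0$, choose each $R_m$ to be an odd multiple of $R_{m-1}$ with
$$R_{m-1}^{1+1/n}\leq R_m\leq3R_{m-1}^{1+1/n}.$$
Put $S_m=R_m^{1-1/n}$ and $W_m=C_1S_m$. Then
\begin{equation}\label{Scales}
S_m\leq3R_{m-1}^{1-2\kappa},\qquad10W_m\leq R_{m-1}\leq S_{m+1}\qquad(m\geq1),
\end{equation}
provided that $R_0$ is large enough. A \emph{tile of level $m$} is a cube of side $R_m$ with center in $R_m\Z^n$. For $m\geq1$, it is a union of tiles of level $m-1$. Let $\calW_m$ be the union of the boundaries of the tiles of level $m-1$.

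\begin{lemma}\label{lemma:Local}
Every tile $T$ of level $m$ carries a $(C,S_m)$-bounded $1$-connection $\Phi_T$ with $(\Phi_T)_1=a$. If $T'\subset T$ is a tile of level $m-1$, then $\Phi_{T'}=u\cdot\Phi_T$ on $T'$ for a $(C,S_m)$-bounded gauge $u$ with $u_1=0$.
\end{lemma}

\begin{proof}
Each component of $\partial_2a+\frac12[a,a]$ has the form $\sum p_ka_k+\sum p_{ij}a_i\wedge a_j$ with constant coefficients. The same expression in the forms $\alpha_i$ is exact, by the part of length two of $F_1(\omega_Y)=0$. Hence $p_k=-\sum p_{ij}c_{ij}^k$, and the component equals $d\sum p_{ij}\xi_{ij}$. We can therefore add a bounded term of length two to $a$, and get an element $\theta$ whose curvature $F_1(\theta)$ is bounded and only has terms of length at least three.

Write $R=R_m$. Rescale $T$ to a unit cube and apply $\delta_{1/R}$. This multiplies the part of length $\ell$ of a connection by $R^{1-\ell}$, and that of the curvature by $R^{2-\ell}$. The curvature of $\theta$ is now at most $C/R$. Applying Lemma~\ref{lemma:Poincare}(a) and scaling back, we get $\Phi_T$ with
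$$(\Phi_T)_1=a,\qquad|(\Phi_T)_\ell|\leq CR^{\ell-2}\quad(\ell\geq2).$$
The connection $\Phi_{T'}$ satisfies the same inequalities, so after the same rescaling the two connections differ by at most $C/R$. Lemma~\ref{lemma:Poincare}(b) gives a gauge $u$ with $u_1=0$ and, in the original units,
$$|u_\ell|\leq CR^{\ell-1},\qquad|du_\ell|\leq CR^{\ell-2}.$$
Only lengths $\ell\leq n$ occur. For these, $R^{\ell-2}\leq S_m^{\ell-1}$ and $R^{\ell-1}\leq S_m^\ell$.
\end{proof}

The point of the lemma is that the scale $S_m$ is smaller than the side of $T'$ by a power. This is where the relations \eqref{Relations} are used.

\subsection{Gluing the tiles}
Let $\Lambda_0\geq2$ be a constant large enough for the proof below, and put $\Lambda_m=C_1\Lambda_{m-1}S_m^\ve$.

\begin{lemma}\label{lemma:Glue}
Every tile $T$ of level $m$ carries a $1$-connection $\varphi_T$ and a form $\beta_T$ with $(\varphi_T)_1=a+d\beta_T$ such that the following hold.
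\begin{enumerate}[\rm (a)]
\item $\varphi_T=\Phi_T$ and $\beta_T=0$ at distance less than $2S_{m+1}$ from $\partial T$.
\item $\varphi_T$ is $(\Lambda_m,S_m)$-bounded on $T$, and $(\Lambda_m,1)$-bounded at distance greater than $4S_{m+1}$ from $\partial T$. Also, $|\beta_T|\leq\Lambda_m^nS_m$.
\item If $T'\subset T$ is a tile of level $m-1$, then $\varphi_T=\varphi_{T'}$ and $\beta_T=\beta_{T'}$ at the points of $T'$ whose distance is greater than $W_m$ from $\partial T'$ and greater than $4S_{m+1}$ from $\partial T$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $m=0$, take $\varphi_T=\Phi_T$ and $\beta_T=0$, with $\Lambda_0$ large.

For $m\geq1$, call a tile $T'\subset T$ of level $m-1$ \emph{inner} if its distance from $\partial T$ is at least $2S_{m+1}$. By \eqref{Scales}, the inner tiles form a cube $T^\circ$ that contains all points of $T$ at distance at least $3S_{m+1}$ from $\partial T$.

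On an inner tile $T'$, take the gauge $u$ of Lemma~\ref{lemma:Local}. Choose a $(2/S_m)$-Lipschitz cutoff $\chi$ that vanishes near $\partial T'$ and equals $1$ at distance at least $S_m$ from $\partial T'$. The gauge $\chi u$ is still $(C,S_m)$-bounded. The connection $(\chi u)\cdot\Phi_T$ equals $\Phi_T$ near $\partial T'$, and it equals $\Phi_{T'}$ at distance greater than $S_m$ from $\partial T'$. By (a) for $T'$, we may replace it with $\varphi_{T'}$ on the latter set.

Doing this in all inner tiles, and keeping $\Phi_T$ elsewhere, gives a connection $\omega$ on $T$. We have $\omega_1=a+d\beta'$, where $\beta'$ equals $\beta_{T'}$ on each inner tile and vanishes elsewhere. If $\Lambda_0$ is large, then $\omega$ is $(\Lambda_{m-1},S_m)$-bounded. It is $(\Lambda_{m-1},1)$-bounded on the set $A$ of points in inner tiles at distance greater than $4S_m$ from $\calW_m$.

Apply Proposition~\ref{prop:lower} with this set $A$, and with $B$ the complement of the interior of $T^\circ$. Let $\varphi_T=\omega'$ and $\beta_T=\beta'+\beta$. The three statements follow from those of the proposition, using $C_0S_m\leq S_{m+1}$ and the choice of $C_1$.
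\end{proof}

For $x\in\R^n$, let $\mu(x)$ be the largest $m\geq1$ with $\dist(x,\calW_m)\leq W_m$, and let $\mu(x)=0$ if there is none. This number is finite, since $\calW_m$ has distance $R_{m-1}/2$ from the origin.

\begin{corollary}\label{cor:walls}
There are a $1$-connection $\varphi$ and a form $\beta$ on $\R^n$ with $\varphi_1=a+d\beta$, such that $\Dil\varphi\leq\Lambda_{\mu(x)}$ near each point $x$, and $|\beta|\leq\Lambda_m^nS_m$ where $|x|<R_m/3$.
\end{corollary}

\begin{proof}
Let $T_m$ be the tile of level $m$ centered at the origin. By Lemma~\ref{lemma:Glue}(c), the pairs $(\varphi_{T_j},\beta_{T_j})$ with $j\geq m$ agree where $|x|<R_m/3$. They define $\varphi$ and $\beta$.

For $j>\mu(x)$, the point $x$ has distance greater than $W_j\geq4S_j$ from $\calW_j$. Repeated use of (c) shows that near $x$ we have $\varphi=\varphi_T$, where $T$ is the tile of level $\mu(x)$ that contains $x$. The bound then follows from (b).
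\end{proof}

The numbers $\log R_m$ grow exponentially, and $\sum_{j\leq m}\log R_j\leq(n+1)\log R_m$. Hence, for all large $m$,
\begin{equation}\label{Growth}
\Lambda_m\leq R_m^{(n+2)\ve}\leq R_{m-1}^{2(n+2)\ve}.
\end{equation}

\section{Contracting the walls}\label{sec:Contract}
We now construct maps of $\R^n$ that stay close to the identity and have Lipschitz constant close to $1$, but whose derivative is very small at the points mapped into a wall. The preimage of the wall is then highly corrugated. We begin in the plane, with coordinates $(x,y)$. Norms of derivatives in this section are operator norms.

\begin{lemma}\label{lemma:Plane}
There is an absolute constant $p$ with the following property. For $\eta\in(0,1]$ and $\Lambda\geq2$, put $\tau=e^{-p/\eta^3}\Lambda^{-p}$. Then there is a smooth map $\Theta:\R^2\to\R^2$, equal to the identity for $|y|\geq1$, such that
$$|\Theta-\id|\leq1,\qquad|d\Theta|\leq1+\eta,\qquad|d\Theta|\leq1/\Lambda\ \text{ on }\Theta^{-1}\{|y|\leq\tau\}.$$
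\end{lemma}

\begin{proof}
Fix a smooth function $\chi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$. For small $s>0$, choose a smooth odd function $\rho$ with $0<\rho'\leq1+s$, with $\rho'=s/4$ on $[-s^2,s^2]$, and with $\rho(v)=v$ for $|v|\geq1$. Define $\sigma_s=(F,G)$ by
$$F=x+\chi(y)\big(sy\cos x-\tfrac38s^2\sin2x\big),\qquad G=\rho\big(y-s\chi(y)\sin x\big).$$
This map is the identity for $|y|\geq2$. For an absolute constant $c_1$, it satisfies $|\sigma_s-\id|\leq c_1s$ and $|d\sigma_s|\leq1+c_1s$.

If $|G|\leq s^3/4$, then $|y|<1$ and $y=s\sin x+O(s^2)$. At such a point,
\begin{align*}
|\nabla F|^2&=1+s^2\big(-2\sin^2x-\tfrac32\cos2x+\cos^2x\big)+O(s^3)=1-\tfrac12s^2+O(s^3),\\
|\nabla G|^2&=\tfrac1{16}s^2+O(s^4).
\end{align*}
Hence, there is an absolute constant $s_0\leq\min\{1,1/c_1\}$ such that $|d\sigma_s|\leq1-s^2/8$ on $\sigma_s^{-1}\{|y|\leq s^3/4\}$ whenever $s\leq s_0$.

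Given $s_1,\dots,s_J\leq s_0$, put $r_1=1/2$ and $r_{i+1}=r_is_i^3/8$. Define
$$\Theta_i(z)=r_i\sigma_{s_i}(z/r_i),\qquad\Sigma_i=\{|y|\leq2r_i\},\qquad\Theta=\Theta_J\circ\dots\circ\Theta_1.$$
The map $\Theta_i$ is the identity outside $\Sigma_i$. Thus $\Theta_i^{-1}(\Sigma_{i+1})\subset\Sigma_i$, and $|d\Theta_i|\leq1-s_i^2/8$ on this preimage. Also, $|\Theta-\id|\leq\sum_ir_i\leq1$.

Follow a point $z$ through the composition, and let $i$ be the last index for which the input of $\Theta_i$ lies in $\Sigma_i$. If there is none, then $d\Theta(z)=\id$. Otherwise, the later maps act as the identity near the corresponding points, and each earlier map $\Theta_j$ has its output in $\Sigma_{j+1}$. Therefore
$$|d\Theta(z)|\leq(1+c_1s_i)\prod_{j<i}(1-s_j^2/8).$$
If $\Theta(z)\in\Sigma_{J+1}$, then all $J$ factors contract.

Let $s=\min\{s_0,\eta/c_1\}$. Take the first $\lceil8/s^2\rceil$ of the numbers $s_j$ equal to $s$, and the remaining $\lceil8s_0^{-2}\log\Lambda\rceil$ equal to $s_0$. The factors of the first group have product at most $1/2$, which compensates for $1+c_1s_0\leq2$. It follows that $|d\Theta|\leq1+\eta$ everywhere, and that $|d\Theta|\leq1/\Lambda$ on $\Theta^{-1}(\Sigma_{J+1})$. Finally, $2r_{J+1}\geq\tau$ for a suitable $p$.
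\end{proof}

\begin{lemma}\label{lemma:Contract}
There is $p\geq1$, depending only on $n$, with the following property. Let $\eta\in(0,1]$, $\Lambda\geq2$ and $W>0$, and assume that
$$\Delta:=e^{p/\eta^3}\Lambda^pW\leq R/10.$$
Let $\calW$ be the union of the hyperplanes $x_j\in R(\Z+\frac12)$, $1\leq j\leq n$. Then there is a smooth map $\psi:\R^n\to\R^n$, equal to the identity at distance greater than $\Delta$ from $\calW$, such that
$$|\psi-\id|\leq\Delta,\qquad|d\psi|\leq1+\eta,\qquad|d\psi|\leq1/\Lambda\ \text{ on }\psi^{-1}\{\dist(\cdot,\calW)\leq W\}.$$
\end{lemma}

\begin{proof}
Take $\Theta$ and $\tau$ from Lemma~\ref{lemma:Plane} for $\eta/(2n^2)$ and $\Lambda'=2\sqrt n\,\Lambda$. List the pairs $(i,j)$ with $i\neq j$ in order of increasing $j$. Choose scales $r_k$ with $r_{k+1}=\tau r_k/4$, such that the last one is $2W/\tau$. Then $2r_1\leq\Delta$ for a suitable $p$.

If $(i,j)$ is the $k$-th pair, let $\psi_k$ act on the coordinates $(x_i,x_j)$ by a copy of $\Theta$, rescaled by $r_k$, around each of the hyperplanes $x_j\in R(\Z+\frac12)$. Let $\psi$ be the composition of these maps, with $\psi_1$ applied first. All claims except the last are immediate.

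Suppose that $\psi(x)$ is within $W$ of a hyperplane on which $x_j$ is constant. The maps following $\psi_k$ move points by at most $\tau r_k/2$ in total, and $W\leq\tau r_k/2$. Hence, each of the $n-1$ consecutive maps $\psi_k$ with second index $j$ has its output within $\tau r_k$ of the hyperplane. Its derivative contracts the $(x_i,x_j)$-plane by the factor $1/\Lambda'$ and fixes the other coordinates. The product of these $n-1$ derivatives takes a unit vector to a vector with all coordinates at most $1/\Lambda'$. The remaining factors have product of norms at most $2$, and so $|d\psi(x)|\leq2\sqrt n/\Lambda'=1/\Lambda$.
\end{proof}

\section{Proofs of the main results}\label{sec:Proofs}

\subsection{Realizing the forms}
\begin{proof}[Proof of Theorem~\ref{th:main}]
Take $p$ from Lemma~\ref{lemma:Contract}, and choose $\ve$ with $2(n+2)(p+n)\ve\leq\kappa/2$. Let $\varphi$ and $\beta$ be as in Corollary~\ref{cor:walls}, and put
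$$\Delta_m=2e^{pm^6}\Lambda_m^pW_m.$$
We use \eqref{Scales}, \eqref{Growth} and the exponential growth of $\log R_m$. They give a constant $m_0\geq2$ such that
\begin{equation}\label{Small}
\Delta_m+\Lambda_m^nS_m\leq R_{m-1}^{1-\kappa}\leq R_{m-1}/10\qquad(m\geq m_0).
\end{equation}
In particular, $\sum_{m_0\leq j<m}\Delta_j\leq R_{m-2}\leq W_m$.

For $m\geq m_0$, let $\psi_m$ be the map of Lemma~\ref{lemma:Contract} for the walls $\calW_m$, with parameters $m^{-2}$, $\Lambda_m$ and $2W_m$. Define
$$\psi=\lim_{m\to\infty}\psi_{m_0}\circ\psi_{m_0+1}\circ\dots\circ\psi_m.$$
Where $|x|\leq R_m/4$, all the maps $\psi_j$ with $j>m$ are the identity. Hence $\psi$ is smooth, and $|d\psi|\leq\prod_m(1+m^{-2})\leq4$.

Suppose that $\mu(\psi(x))=m\geq m_0$. The maps applied after $\psi_m$ move points by at most $W_m$ in total, so the output of $\psi_m$ lies within $2W_m$ of $\calW_m$. Thus $|d\psi(x)|\leq4/\Lambda_m$. Together with Corollary~\ref{cor:walls}, this shows that
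$$\Dil(\psi^*\varphi)\leq C\Lambda_{m_0}\qquad\text{on }\R^n.$$

Since $a$ is closed and bounded, the straight line homotopy from $\id$ to $\psi$ gives $\psi^*a=a+d\beta'$ with $|\beta'|\leq C|\psi-\id|$. Therefore
$$(\psi^*\varphi)_1=a+d(\beta'+\psi^*\beta).$$
Let $m\geq m_0$ be minimal with $|x|\leq R_m/4$. By \eqref{Small}, we have $|\psi(x)-x|\leq CR_{m-1}^{1-\kappa}$ and $|\psi(x)|<R_m/3$. It follows that
$$|\beta'+\psi^*\beta|(x)\leq CR_{m-1}^{1-\kappa}\leq C(1+|x|)^{1-\kappa}.$$

Finally, apply Lemma~\ref{lemma:Shadow} to $\psi^*\varphi$ on the cube $[-j,j]^n$, with $Z=Y$ and $\lambda$ constant. We get $C$-Lipschitz maps $f_j$ and forms $\gamma_j$ with
$$f_j^*(\omega_Y)_1=(\psi^*\varphi)_1+d\gamma_j,\qquad|\gamma_j|\leq C.$$
Along a subsequence, $f_j$ converges locally uniformly to a $C$-Lipschitz map $f$, and $\gamma_j$ converges weak-$*$ to a bounded form $\gamma$. By the weak continuity of minors, $f_j^*\alpha_i$ converges weak-$*$ to $f^*\alpha_i$. Hence $f^*(\omega_Y)_1=a+d(\beta'+\psi^*\beta+\gamma)$, and the result follows by taking components.
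\end{proof}

\subsection{Comparing degrees}
\begin{proof}[Proof of Theorem~\ref{th:degree}]
The function $D_M$ is positive, and it is nondecreasing because we can precompose with a homothety. For each $\lambda\geq1$, we also have
\begin{equation}\label{Doubling}
D_M(\lambda R)\leq C(\lambda)D_M(R).
\end{equation}
Indeed, identify the ball with a cube by a bi-Lipschitz map and subdivide the cube. This divides $B_{\lambda R}$ into $C(\lambda)$ pieces, each of which is the image of $B_R$ under an injective $1$-Lipschitz map.

Take $Y=M$, with $\vol_M$ as one of the forms $\alpha_i$. Let $Y'$ be a compact Riemannian manifold, possibly with boundary, and let $h:H^*(M;\R)\to H^*(Y';\R)$ be a homomorphism of graded algebras. Choose smooth forms $\alpha_i'$ representing $h[\alpha_i]$, and let $\alpha'$ be the one corresponding to $\vol_M$. The forms $\alpha_i'\wedge\alpha_j'-\sum_kc_{ij}^k\alpha_k'$ are exact, and we fix primitives for them.

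Any $1$-Lipschitz map $f':B_R\to Y'$ extends to $\R^n$. The forms $a_i=(f')^*\alpha_i'$ satisfy \eqref{Relations}, with a bound that does not depend on $f'$ or $R$. Theorem~\ref{th:main} and Stokes' theorem give a $C$-Lipschitz map $f$ with
$$\Big|\int_{B_R}f^*\vol_M-\int_{B_R}(f')^*\alpha'\Big|\leq CR^{n-\kappa}.$$
Rescaling $f$ and using \eqref{Doubling}, we obtain
\begin{equation}\label{Compare}
\Big|\int_{B_R}(f')^*\alpha'\Big|\leq CD_M(R)+CR^{n-\kappa}\qquad(R\geq2).
\end{equation}

To prove (b), let $Y'$ be the formal space $K$ of Section~\ref{sec:Lower}, and let $h$ be an isomorphism. Fix a smooth singular $n$-cycle of $K$ on which $\alpha'$ has integral $1$. By \eqref{SelfMaps}, the form $r_q^*\alpha'$ has integral $q^n$ on this cycle. Its integral over one of the simplices is therefore at least $cq^n$ in absolute value. Identifying this simplex with a ball, we get a $1$-Lipschitz map $f':B_R\to K$ with $R=Cq(\log q)^d$ and
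$$\Big|\int_{B_R}(f')^*\alpha'\Big|\geq cq^n\geq cR^n(\log R)^{-nd}.$$
By \eqref{Compare}, statement (b) holds for these radii when $q$ is large. Consecutive radii have bounded ratio, so (b) follows for all $R\geq2$ by monotonicity.

To prove (a), let $Y'=M'$. Since $h$ is injective, we can take $\alpha'$ to be a nonzero multiple of $\vol_{M'}$. Then \eqref{Compare} gives $D_{M'}(R)\leq CD_M(R)+CR^{n-\kappa}$. By (b), the last term is at most $CD_M(R)$.
\end{proof}

When the growth is maximal, it is attained by a single map. This is the situation considered in \cite[Question 1.2]{MY26}.

\begin{corollary}\label{cor:elliptic}
A closed simply connected $n$-manifold $M$ is elliptic if and only if $H^*(M;\R)$ embeds in $\wedge^*\R^n$.
\end{corollary}

\begin{proof}
The condition is necessary by \eqref{Upper}. Conversely, given an embedding $h$, apply Theorem~\ref{th:main} to the constant forms $a_i=h[\alpha_i]$ with $\xi_{ij}=0$. The resulting map satisfies $\big|\int_{B_R}f^*\vol_M\big|=cR^n+O(R^{n-\kappa})$ with $c>0$.
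\end{proof}

\begin{remark}
Theorem~\ref{th:main} also produces non-constant scaling limits. Let $a_i$ be bounded closed forms on the unit ball that satisfy \eqref{Relations} with $\xi_{ij}=0$. Apply the theorem to the forms with coefficients $a_i(x/R)$, and scale back. This gives $CR$-Lipschitz maps $f_R:B_1\to Y$ such that $R^{-\deg\alpha_i}f_R^*\alpha_i$ converges weak-$*$ to $a_i$. Conversely, every such limit satisfies the relations with $\xi_{ij}=0$, see \cite[Section 2.2]{MY26}.
\end{remark}

\section{Examples in dimension seven}\label{sec:Seven}
Seven is the smallest dimension of a non-formal closed simply connected manifold. Let $M$ be a closed simply connected $7$-manifold with Betti numbers $b_2=k\geq1$ and $b_3=0$. Then $H^4(M;\R)=0$, so the only nonzero product in positive degrees is the Poincar\'e pairing of $H^2$ with $H^5$. Thus $M$ has the real cohomology ring of the connected sum $N_k$ of $k$ copies of $S^2\times S^5$. By Theorem~\ref{th:degree},
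$$cD_{N_k}(R)\leq D_M(R)\leq CD_{N_k}(R)\qquad(R\geq2).$$

An embedding of this ring in $\wedge^*\R^7$ amounts to a $k$-dimensional space of two-forms whose products all vanish, together with a dual system of five-forms. All elements of such a space are decomposable. It is therefore contained in $\theta\wedge\R^7$ for a one-form $\theta$, or in $\wedge^2U$ for a three-dimensional space $U$. Hence, an embedding exists exactly when $k\leq6$. We conclude that $D_M(R)$ is comparable to $R^7$ for $k\leq6$, while for $k\geq7$ there are $e_1,e_2>0$ with
$$cR^7(\log R)^{-e_1}\leq D_M(R)\leq CR^7(\log R)^{-e_2}.$$

Non-formal manifolds of this type exist for every $k\geq2$. The example of \cite{MY26} is the pullback of the Hopf fibration $S^7\to S^4$ under a map $S^2\times S^2\to S^4$ of degree one. It has $b_2=2$, $b_3=0$ and a nonzero triple Massey product, which persists after taking the connected sum with $k-2$ copies of $S^2\times S^5$. By \cite{BGM24}, the maximal degree of $L$-Lipschitz self-maps of this connected sum is smaller than that of $N_k$ by a power of $L$. For maps from balls, the two manifolds have the same degree growth up to a constant factor.

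\end{document}
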